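\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mI}{\mathcal I}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mT}{\mathcal T}
\newcommand{\mU}{\mathcal U}
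\newcommand{\mX}{\mathcal X}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Dom}{\om\cdot\pa_\ph}
\newcommand{\ba}{\bar a}
\newcommand{\bb}{\bar b}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\title{\Large\textbf{Invariant tori of the Benjamin-Ono and KdV equations\\ under perturbations of arbitrarily high order}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}[c]{140mm}
\small
\textbf{Abstract.}
Almost every finite gap torus of the periodic Benjamin-Ono and KdV equations, of any dimension and size, is shown to persist under Hamiltonian perturbations that contain more derivatives than the equation itself. The number of derivatives is arbitrary. The only hypothesis is the Legendre condition, namely the positivity of the leading coefficient of the perturbation on the torus. The perturbed tori are smooth and linearly stable, and they exist for a set of values of the perturbation parameter that has density one at zero.

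The hypothesis cannot be dropped. There are perturbations of order three for Benjamin-Ono, and of order five for KdV, for which every smooth solution is stationary.

The linearized operator is not conjugated to constant coefficients by pseudo-differential transformations. Instead, a Nash-Moser iteration corrects the torus together with finitely many of its Floquet solutions, and the remaining ones are replaced by WKB quasi-modes.
\end{minipage}
\end{center}

\emph{2020MSC:} 37K55, 35B15, 35B25, 35Q53.

\section{\large The problem and main results}

This paper deals with the Hamiltonian equations
\begin{equation}\label{eq}
u_t=\pa_x\nabla H_\e(u),\qquad H_\e=H_0+\e P,\qquad
H_0(u)=\int_\T\Big(\frac12\,u|D|^{d-1}u+\frac\kappa6\,u^3\Big)dx,
\end{equation}
where $\e>0$, $D=-i\pa_x$, and $u$ is real with zero mean in $x\in\T=\R/2\pi\Z$. The pair $(d,\kappa)$ is either $(2,-2)$ or $(3,6)$. For $\e=0$ these are the Benjamin-Ono and the KdV equation,
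\[
u_t=\mH u_{xx}-2uu_x,\qquad u_t=-u_{xxx}+6uu_x,
\]
where $\mH=-i\,\mathrm{sign}(D)$ is the Hilbert transform. The perturbation is
\[
P(u)=\int_\T f(x,u,\mH u,u_x,\mH u_x,\ldots,\pa_x^ku,\mH\pa_x^ku)\,dx,
\qquad f\in C^\infty(\T\times\R^{2k+2};\R),
\]
with no restriction on $k$.

The Hessian of $P$ is a sum of operators $A^Tf_{AA'}A'$, where $A,A'$ are of the form $\pa_x^l$ or $\mH\pa_x^l$, and $f_{AA'}$ is a second derivative of $f$ evaluated along $u$. On positive frequencies $\mH$ acts as $-i$. Replacing every $\mH$ by $-i$ turns the Hessian into a formally self-adjoint differential operator
\begin{equation}\label{Hess}
\sum_{l=0}^{m-1}b_l[u](x)\,D^l,\qquad a[u]:=b_{m-1}[u].
\end{equation}
Here $m-1$ is the largest $l$ such that $b_l[u]\not\equiv0$ for some $u$. We call $m\le 2k+1$ the \emph{order} of the perturbation and $a[u]$, which is real, its \emph{leading coefficient}. For a local density $f(x,u,\ldots,u^{(k)})$ that is not affine in the last variable, one has $m=2k+1$ and $a=\pa^2_{u^{(k)}}f$. We always assume
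\[
m>d .
\]

Let $S$ be a set of $n\ge1$ positive integers. The finite gap solutions of the unperturbed equation with open gaps in $S$ are $q_I(\ph+\om(I)t,x)$, where $I\in(0,\infty)^S$ are the actions, $\ph\in\T^n$ the angles, and $\om(I)\in\R^n$ the frequencies (see Section \ref{sec:setting}). Let $\mI_P$ be the open set of the actions $I$ that satisfy the \emph{Legendre condition}
\begin{equation}\label{Leg}
a[q_I(\ph,\cdot)](x)>0\qquad\forall(\ph,x)\in\T^n\times\T.
\end{equation}
Let $\mJ:=\Z\setminus(\{0\}\cup S\cup-S)$, and let $L^2_0$ be the space of complex $L^2$ functions on $\T$ with zero mean.

\begin{theorem}\label{thm:main}
Let $P$ have any order $m>d$, let $S$ be as above, and let $r_0\ge1$ be an integer. For almost every $I\in\mI_P$ there exist constants $C,\alpha_0>0$ and a measurable set $\mG\subset(0,1)$, with
\[
\frac{|\mG\cap(0,\e_*)|}{\e_*}\ge1-C\e_*^{\alpha_0}\qquad\forall\e_*\in(0,1),
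\]
such that the following holds for every $\e\in\mG$.

$(i)$ There is a real function $u_\e\in C^\infty(\T^n\times\T)$, with zero mean in $x$ and $\|u_\e-q_I\|_{C^{r_0}}\le\e^{1/2}$, such that $u_\e(\ph+\om(I)t,x)$ solves \eqref{eq} for every $\ph$.

$(ii)$ The torus $u_\e$ is linearly stable. Precisely, there is a Riesz basis $(e_j(\ph,\cdot))_{j\ne0}$ of $L^2_0$, with bounds uniform in $\ph$, such that the substitution $v=\sum c_j(t)e_j(\ph+\om(I)t,x)$ transforms the equation linearized at this solution into
\[
\dot c_s=c_{-s},\quad\dot c_{-s}=0\quad(s\in S),\qquad\quad\dot c_j=i\lm_jc_j,\quad\lm_j\in\R\quad(j\in\mJ).
\]

If $a=a(x)>0$ does not depend on $u$, no value of $\e$ has to be excluded: in any compact subset of $(0,\infty)^S$, $(i)$ and $(ii)$ hold for all $I$ outside a set whose measure tends to zero as $\e\to0$.
\end{theorem}

The second result shows what can happen when the leading coefficient changes sign.

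\begin{theorem}\label{thm:no}
There is a dense set of functions $g\in C^\infty(\T\times\R)$ such that the perturbation
\[
P(u)=\int_\T\Big(\frac12\sin x\,(\pa_x^{d-1}u)^2+g(x,u)\Big)dx,
\]
of order $m=2d-1$, has the following property. For every $\e>0$ and every open time interval, all $C^\infty$ solutions of \eqref{eq} on that interval are independent of time.
\end{theorem}

\begin{remark}
$(i)$ Condition \eqref{Leg} holds on all tori if
\[
f=\tfrac12\,a(x,u,\ldots,u^{(k-1)})\,(u^{(k)})^2+f_1(x,u,\ldots,u^{(k-1)})
\]
with $a>0$ and $f_1$ arbitrary. The simplest case is the Kawahara equation $u_t=-u_{xxx}+6uu_x+\e\pa_x^5u$.

$(ii)$ The perturbation can be purely nonlinear. Let $f=(\sum_{l<k}(u^{(l)})^2)^p\,(u^{(k)})^2$ with an integer $p\ge1$. Finite gap potentials are analytic and not identically zero. Hence, by compactness, \eqref{Leg} holds on any given compact set of actions once $k$ is large. The linear part of \eqref{eq} at $u=0$ then has order $d$, while the nonlinearity has order $2k+1$.
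\end{remark}

\section{\large Background, questions and comments}

The quantity that has organized KAM theory for unbounded perturbations is the gap $\gamma=d-m$ between the order of the linear part and that of the perturbation. Kuksin \cite{Ku} and Kappeler \& P\"oschel \cite{KP} proved the persistence of the finite gap tori of KdV for $\gamma=2$. Liu \& Yuan \cite{LY} reached $\gamma=1$, with an application to Benjamin-Ono. Building on the work of Iooss, Plotnikov \& Toland \cite{IPT}, Baldi \cite{Ba} found periodic solutions of Benjamin-Ono type equations with $\gamma=0$.

Small quasi-periodic solutions with $\gamma=0$ were then constructed by Baldi, Berti \& Montalto \cite{BBM1,BBM2}, Feola \& Procesi \cite{FP} and Giuliani \cite{Gi}. The closest result to ours is that of Berti, Kappeler \& Montalto \cite{BKM}: finite gap tori of KdV of any size persist for densities $f(x,u,u_x)$, namely for $\gamma=0$. The recent constructions of infinite-dimensional tori by Wu \& Yuan \cite{WY} and Huang \cite{Hu} concern perturbations of order one. In the gravity water waves problem \cite{IPT,BBHM} a transport term does exceed the dispersion, which has order $1/2$, but a change of variable straightens it. To our knowledge, no KAM theorem was available in which the perturbation brings a dispersion of higher order than the unperturbed one.

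Two questions lie behind the present work.
\begin{itemize}
\item Kappeler and P\"oschel \cite[p.~19]{KP} asked whether their theorem extends to perturbations of KdV containing higher order terms. The papers \cite{BBM2,BKM} answer this for order three.
\item Baldi \cite[Section 2]{Ba} asked for the limiting value of $\gamma$, that is, for the largest number of derivatives in the nonlinearity that is compatible with invariant tori.
\end{itemize}
By Theorem \ref{thm:main}, under the Legendre condition there is no limiting value. By Theorem \ref{thm:no}, without a condition of this kind the theory fails at the first order beyond the quasi-linear one: at $\gamma=-1$ for Benjamin-Ono, and at $\gamma=-2$ for KdV, where local densities only give odd orders. We do not treat the case $a<0$, in which the dispersion relation is not monotone, or the case $a\ge0$ with zeros.

\medskip

The difficulty is that the perturbation is singular. At positive frequencies $\xi$, the symbol of the linearized vector field is essentially $\xi^d+\e a(\ph,x)\xi^m$. For $\xi\gg\e^{-1/(m-d)}$ the second term dominates, and its coefficient is not close to a constant. The symbol is not homogeneous, so in general no change of the variable $x$ makes it independent of $x$ at all frequencies. The proof uses three ingredients instead.

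\emph{Quasi-modes.} For each large $j$ we construct a WKB approximation of the $j$-th Floquet solution, uniformly in $\e$. These functions are almost orthogonal for the symplectic form, again uniformly in $\e$. Their completeness is then only a question of Fredholm index, which can be settled at fixed $\e$.

\emph{A slowly converging iteration.} The Floquet solutions are kept much less accurate than the torus, and the frequency cut-off grows only by a small power at each step. Every loss by a fixed power of the cut-off is then harmless. This is why the order $m$ plays no role.

\emph{Monotonicity in $\e$.} Where the perturbation dominates, the dependence of the Floquet exponents on $\om$ is out of control. We show that there the group velocity is strictly increasing in $\e$, and this gives the measure estimate.

Several tools are borrowed. The WKB recursion is a mode by mode counterpart of the descent method of \cite{IPT,Ba}, and it is related to the adiabatic theory for growing spectral gaps \cite{Ho}. Correcting a torus together with its Floquet bundles is classical in finite dimension; see Luque \& Villanueva \cite{LV} for a version without action-angle variables. Melnikov conditions that lose space derivatives were used in \cite{BBHM}. The completeness argument is Bari's theorem on quadratically close systems.

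The mechanism behind Theorem \ref{thm:no} is degenerate dispersion, which is known to make Cauchy problems ill-posed \cite{ASWY,JO}. Our proof combines positive commutator estimates as in \cite{CKS}, H\"ormander's duality argument for non-solvability \cite{Hor}, and prevalence \cite{HSY}.

\medskip

Section \ref{sec:setting} fixes the notation. The quasi-modes are constructed in Section \ref{sec:WKB}, and they are used in Section \ref{sec:inv} to invert the linearized operator approximately. Section \ref{sec:NM} contains the iteration, the measure estimate and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:no} is proved in Section \ref{sec:no}. Three auxiliary statements are proved in the appendices.

\section{\large Functional setting}\label{sec:setting}

\subsection{The unperturbed tori}

Let $\mathfrak h^s$ be the space of complex sequences $(\zeta_j)_{j\ge1}$ with $\sum j^{2s}|\zeta_j|^2<\infty$. We write $\la\cdot\ra_x$ and $\la\cdot\ra_\ph$ for averages, and $\pa_x^{-1}g$ for the zero mean primitive of $g-\la g\ra_x$. From now on ``zero mean'' refers to $x$. On zero mean functions, the symplectic form is the complex bilinear, antisymmetric form
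\[
\Om(g,g'):=\la(\pa_x^{-1}g)\,g'\ra_x .
\]
We use the following facts about the unperturbed equation.
\begin{itemize}
\item[(B1)] There is a map $\Psi$ that, for every integer $s\ge0$, is a real analytic diffeomorphism of $\mathfrak h^{s+1/2}$ onto the real zero mean functions in $H^s(\T)$. The form $\Psi^*\Om$ is a nonzero constant multiple of $i\sum d\zeta_j\wedge d\bar\zeta_j$. In these coordinates the equation is $\dot\zeta_j=i\om_j\zeta_j$, where the real numbers $\om_j$ depend only on the actions $I_l=|\zeta_l|^2$.
\item[(B2)] For actions supported on $S$, each $\om_j$ is real analytic on $(0,\infty)^S$. The function $\om_j-j^d$ and its first derivatives are $O(j^{d-2})$, locally uniformly.
\item[(B3)] Put $\om=(\om_s)_{s\in S}$, $\om_0=0$, $\om_{-j}=-\om_j$. Then $\det(\pa\om/\pa I)\not\equiv0$, and $\om\cdot\ell+\om_j-\om_{j'}\not\equiv0$ for all $\ell\in\Z^n$ and all $j\ne j'$ in $\mJ\cup\{0\}$.
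\end{itemize}
For KdV these are proved in \cite{KP}; for (B2) and (B3) see \S15 there, and also \cite[Section 3]{BKM}. For Benjamin-Ono, (B1) is proved in \cite{GK} and \cite[Theorem 1.1]{GKT}, and by \cite{GK}
\begin{equation}\label{BOfreq}
\om_j=j^2-2\sum_{s\in S}\min(j,s)\,I_s .
\end{equation}
This formula gives (B2), and we deduce (B3) from it in Appendix A.

By definition $q_I(\ph,\cdot)=\Psi(\zeta)$, where $\zeta_s=\sqrt{I_s}\,e^{i\ph_s}$ for $s\in S$ and $\zeta_j=0$ otherwise. By (B3), countably many sets that $\om(\cdot)$ maps diffeomorphically onto closed cubes cover $\mI_P$ up to a null set. We fix one such cube $\mQ$, and we regard $q$ and $\om_j$ as functions of $\om\in\mQ$. For small $\e_0>0$, our parameters are
\[
(\om,z)\in\mQ\times[0,1],\qquad\e=\e_0e^z .
\]

\subsection{Norms and frequency scales}

Let $\mO\subset\mQ\times[0,1]$ be compact. For a function $g$ on $\mO\times\T^n\times\T$, let $\|g\|$ be its supremum plus its Lipschitz constant with respect to $(\om,z)$. Let $\|g\|_s$ be the largest norm of its derivatives in $(\ph,x)$ of order at most $s$. The same notation is used for functions of fewer variables and for finite matrices. One has $\|gg'\|\le\|g\|\|g'\|$ and $\|\mH g\|\le C\|\pa_xg\|$.

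Put $M:=m+1$. For $K\ge2$ we write
\[
g\prec_KA\qquad\text{if}\qquad\|\pa_\ph^\alpha\pa_x^\beta g\|\le C_{\alpha\beta}\,A\,K^{M|\alpha|+\beta}\quad\forall\alpha,\beta .
\]
All constants denoted by $C$ are independent of $K$, $\e_0$, $\mO$ and of the mode indices. The letter $c$ denotes \emph{exponents that depend only on $n$ and $k$}; it may increase from line to line. An inequality containing $C_p$ is meant to hold for every $p$.

Let $\mT_K$ be the space of trigonometric polynomials spanned by $e^{i(\ell\cdot\ph+jx)}$ with $|\ell_s|\le K^M$ and $|j|\le K$. Let $\Pi_K$ be the Fourier multiplier $\chi_0(j/K)\prod_s\chi_0(\ell_s/K^M)$, where $\chi_0\in C_c^\infty(-1,1)$ is real, even and equal to $1$ near $0$. It is uniformly bounded for $\|\cdot\|$. For $K'\ge K$,
\begin{align}
g\in\mT_K&\quad\Rightarrow\quad g\prec_K\|g\|,\label{S1}\\
g\prec_KA&\quad\Rightarrow\quad\|g-\Pi_{K'}g\|_s\le C_{p}\,A\,K^{Ms}(K/K')^p,\label{S2}\\
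g\prec_KK^c&\quad\Rightarrow\quad\|g\|_s\le CK^{2Ms}\|g\|+C_pK^{-p},\label{S3}
\end{align}
with constants that also depend on $s$. The first is Bernstein's inequality. The second holds because $(1-\chi_0(t))/t^p$ is the Fourier transform of an integrable function for $p\ge2$. The third follows from the first two with $K'=K^2$.

\subsection{The equation and its linearization}

We look for a real zero mean function $u(\ph,x)$ such that
\[
F(u):=\Dom u-\pa_x\nabla H_\e(u)=0 .
\]
The linearized operator is $L=L(u)=\Dom-\pa_xG$, where the Hessian $G=|D|^{d-1}+\kappa u+\e P''(u)$ is real and symmetric. The symmetry gives, for zero mean $g,g'$,
\begin{equation}\label{sympl}
\Dom\,\Om(g,g')=\Om(Lg,g')+\Om(g,Lg').
\end{equation}
The tangent vectors $T_s:=\pa_{\ph_s}u$, $s\in S$, satisfy
\begin{equation}\label{exact}
LT_s=\pa_{\ph_s}F(u),\qquad\la\Om(T_s,T_{s'})\ra_\ph=0,\qquad\la\Om(F(u),T_s)\ra_\ph=0 .
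\end{equation}
Indeed $\la\Om(T_s,T_{s'})\ra_\ph=-\la\Om(u,\pa_{\ph_s}\pa_{\ph_{s'}}u)\ra_\ph$ is both symmetric and antisymmetric in $s,s'$. The last identity follows from this one and from $2\pi\,\Om(\pa_x\nabla H_\e(u),T_s)=\pa_{\ph_s}H_\e(u)$. On bounded sets for $\|\cdot\|_{2k+3}$, Taylor's formula gives
\begin{equation}\label{Taylor}
\|F(u+v)-F(u)-Lv\|\le C\|v\|_{2k+3}^2,\qquad\|(L(u+v)-L(u))g\|\le C\|v\|_{2k+3}\|g\|_{2k+3}.
\end{equation}

For $r\ge2k+3$, let $\mB_r$ be the set of real zero mean functions $u$, smooth in $(\ph,x)$, with $\|u-q\|_r\le\delta_0$. We fix $\delta_0>0$ so small that $a[u]$ stays between two positive constants on $\mB_r$. This is possible by \eqref{Leg}. If $u\in\mB_r\cap\mT_K$, the chain rule gives $F(u)\prec_KK^c$, and $Lg\prec_KK^cA$ whenever $g\prec_KA$.

\section{\large The linearized equation at high frequencies}\label{sec:WKB}

A function $e^{i\lm t}e(\om t,x)$ solves the linearized equation if $(L+i\lm)e=0$. In this section we solve this equation approximately, with $e$ oscillating in $x$ at a large frequency $\xi$. Put
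\[
h:=\frac1\xi,\qquad w(\xi):=\xi^d+\e\xi^m,\qquad\theta(\xi):=\frac{\e\xi^m}{w(\xi)} .
\]
Then $\pa_z\theta=\theta(1-\theta)$ and $\xi\pa_\xi\theta=(m-d)\theta(1-\theta)$. Uniformity in $\e$ is obtained by treating $(\theta,h)\in[0,1]^2$ as independent variables.

\subsection{The phase}

For $\theta\in[0,1]$ and $a,\Lm>0$, let $Y(\theta,a,\Lm)$ be the positive root $y$ of $(1-\theta)y^d+\theta ay^m=\Lm$. It is smooth, $\pa_\Lm Y>0$, and $Y$ runs from $0$ to $\infty$ with $\Lm$. Hence, for $u\in\mB_r$, there is a unique $\Lm_0(\ph)>0$ such that
\begin{equation}\label{eik}
y_0:=Y(\theta,a[u],\Lm_0)\qquad\text{satisfies}\qquad\la y_0\ra_x=1 .
\end{equation}
Since $y_0=1$ at some $x$, the function $\Lm_0$ stays between two positive constants, and then so does $y_0$.

We call \emph{regular} any expression $Z[u]$ that is obtained from $u$, $\mH u$ and $\Lm_0$ by finitely many of the following operations:
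\begin{itemize}
\item derivatives in $\theta,h,\ph,x$, and the operators $\la\cdot\ra_x$ and $\pa_x^{-1}$;
\item composition with a smooth function of $(\theta,h,\om,x)$ and of previous expressions, whose values stay in a compact subset of its domain.
\end{itemize}

\begin{lemma}\label{lem:reg}
Let $Z$ be regular and let $r$ be large enough. For $u,u'\in\mB_r$,
\[
\|Z[u]\|\le C,\qquad\|Z[u]-Z[u']\|\le C\|u-u'\|_r,\qquad Z[u]\prec_K1\ \text{ if }u\in\mT_K .
\]
These bounds are uniform in $(\theta,h)$, and they also hold with $\theta=\theta(\xi)$, uniformly in $\xi$.
\end{lemma}

\begin{proof} See Appendix B. \end{proof}

Only finitely many regular expressions occur below, and $r$ is taken large enough for all of them.

Let $G_+=D^{d-1}+\kappa u+\e\sum b_l[u]D^l$ be the differential operator obtained from $G$ as in \eqref{Hess}. For a complex function $\s(\ph,x)$, put $\psi=e^{i\xi(x+\s)}$ and $y=1+\s_x$. Since $\psi^{-1}D\psi=\xi(hD+y)$ as operators,
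\begin{gather}
(\Dom-G_+\pa_x)\psi=-iw\,Q\,\psi,\label{Qdef}\\
Q:=(1-\theta)\Big[(hD+y)^d1+h^{d-1}(\kappa uy-\Dom\s)\Big]+\theta\sum_{l=0}^{m-1}h^{m-1-l}\,b_l[u]\,(hD+y)^{l+1}1 .\notag
\end{gather}
Given $N'\ge1$, we choose
\[
\s=\sum_{l=0}^{N'}h^l\s_l(\ph,x),\qquad\Lm=\sum_{l=0}^{N'}h^l\Lm_l(\ph)
\]
so that the polynomial $Q-\Lm$ is divisible by $h^{N'+1}$. At order $h^0$ this is \eqref{eik}, with the real function $\s_0:=\pa_x^{-1}y_0$. For $l\ge1$ the coefficient of $h^l$ in $Q$ is $Q_0\,\pa_x\s_l+Z_l$, where
\[
Q_0=(1-\theta)d\,y_0^{d-1}+\theta m\,a[u]\,y_0^{m-1}\ge C^{-1}.
\]
Since $d\ge2$, the term $Z_l$ involves only $u$ and $\s_0,\ldots,\s_{l-1}$. We take
\[
\Lm_l:=\frac{\la Z_l/Q_0\ra_x}{\la1/Q_0\ra_x},\qquad\s_l:=\pa_x^{-1}\Big(\frac{\Lm_l-Z_l}{Q_0}\Big).
\]
Then $\s_l$, $\Lm_l$ and $h^{-N'-1}(Q-\Lm)$ are regular. The approximate Floquet exponent is
\begin{equation}\label{lm}
\lm(\xi;u):=w(\xi)\,\la\Re\Lm\ra_\ph\quad\text{at }\theta=\theta(\xi),\ h=1/\xi,\qquad\xi\ge1 .
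\end{equation}
At $\theta=0$ one has $y_0=\Lm_0=1$, and $Z_1$ is $\kappa u$ for $d=2$ and $0$ for $d=3$. So $\Lm_1=0$ at $\theta=0$. Therefore $\Lm=1+O(\theta+h^2)$, and
\begin{equation}\label{lmlow}
\|\lm(j;u)-j^d\|\le C(j^{d-2}+\e_0j^m).
\end{equation}

\subsection{The quasi-modes}

\begin{proposition}\label{prop:WKB}
For every $N$ one can choose $N'$ and $r$ so that the following holds for $K$ large. Let $u\in\mB_r\cap\mT_K$, and assume that on $\mO$
\begin{equation}\label{dioph}
|\om\cdot\ell|\ge K^{-1/4}|\ell|^{-n}\qquad\forall\ell\ne0 .
\end{equation}
Then for every integer $j>K^{1/2}$ there is a zero mean function $e_j$ such that
\begin{gather}
\|(L+i\lm(j;u))e_j\|\le Cj^{-N},\qquad\Om(e_j,\bar e_j)=\frac1{ij},\qquad e_j\prec_{\max(K,j)}j^M,\label{WKB1}\\
\|\Om(g,e_j)\|\le C_p\,A\,j^M(R/j)^p\qquad\text{if }g\prec_RA\text{ has zero mean and }K\le R\le j .\label{WKB2}
\end{gather}
\end{proposition}

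\begin{proof}
Take $\xi=j$. Then $\psi$ is periodic, and it is the product of $e^{ij(x+\s_0)}$ and the regular factor $e^{i(\s_1+h\s_2+\ldots)}$. In particular $\|\psi\|\le Cj$.

Let $Z$ be regular. The Fourier coefficient of $Z\psi$ at a frequency $l\le0$ is an oscillatory integral in $x$ whose phase has derivative $jy_0+|l|\ge C^{-1}(j+|l|)$. Integrating by parts a fixed number of times, we find that $(\mH+i)(Z\psi)$ and its first $2k+3$ derivatives in $x$ have norm $O(j^{-N'})$. So $G_+$ can be replaced by $G$ in \eqref{Qdef} up to such errors. Apply $\pa_x/(ij)$ to \eqref{Qdef}, and recall that $\Lm$ does not depend on $x$. The zero mean function $\tilde e:=\psi_x/(ij)=y\psi$ satisfies
\begin{equation}\label{tilde}
\|(L+iw\Lm)\tilde e\|\le Cj^{c-N'} .
\end{equation}

Next we remove $\Im\Lm$. The function
\[
\varrho(\ph):=ij\,\Om(\tilde e,\overline{\tilde e})=\la\bar y\,|\psi|^2\ra_x
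\]
is real and regular. For large $j$ it is bounded below by a positive constant, because $y=y_0+O(h)$. By \eqref{sympl} and \eqref{tilde}, $\Dom\varrho=2w(\Im\Lm)\varrho+O(j^{c-N'})$. Hence
\[
\|(L+iw\,\Re\Lm)(\varrho^{-1/2}\tilde e)\|\le Cj^{c-N'} .
\]
Finally we remove the dependence of $\Re\Lm$ on $\ph$. Put
\begin{equation}\label{ej}
e_j:=e^{i\Theta}\varrho^{-1/2}\,y\,e^{ij(x+\s)},\qquad\Theta:=w\,(\Dom)^{-1}\big(\Re\Lm-\la\Re\Lm\ra_\ph\big).
\end{equation}
Since $\Theta$ is real, the first two statements in \eqref{WKB1} hold for $N'\ge N+c$.

By \eqref{dioph}, $\|(\om\cdot\ell)^{-1}\|\le CK^{1/2}|\ell|^{2n+1}$. The derivatives of $\Lm$ of order at most $3n+2$ are regular, so $\Theta$ and $\pa_\ph\Theta$ are $\prec_KK^{1/2}j^m\le j^M$, after increasing $r$ by one. Thus the total phase $\Phi=\Theta+j(x+\s)$ satisfies
\[
\pa_x\Phi\prec_Kj,\qquad\pa_\ph\Phi\prec_Kj^M,\qquad\|e^{i\Phi}\|\le Cj^M .
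\]
The chain rule gives the last statement in \eqref{WKB1}. For \eqref{WKB2}, write $\Om(g,e_j)=-(ij)^{-1}e^{i\Theta}\varrho^{-1/2}\la g\psi\ra_x$ and integrate by parts $p$ times with $(ijy_0)^{-1}\pa_x$. Each integration gains $j^{-1}$ and costs at most $CR$.
\end{proof}

Now fix the parameters and let $j\to\infty$. Then $\theta=\e/(\e+h^{m-d})$ is a smooth function of $h$, and Taylor's formula at $h=0$ in \eqref{ej} gives, uniformly in $(\ph,x)$,
\begin{equation}\label{asym}
e_j=c_j(\ph)\big(e^{i(jX+\beta)}+O(1/j)\big),\qquad|c_j|=1 .
\end{equation}
Here $c_j$ is continuous, $X-x$ is a smooth real function on $\T^n\times\T$ with $X_x>0$, and $\beta$ is a smooth complex function on $\T^n\times\T$. The error term is not uniform in $\e$, but we only use \eqref{asym} through the following qualitative statement.

\begin{lemma}\label{lem:Fred}
Let $e_j(\ph,x)$, $j\in\Z\setminus\{0\}$, be continuous zero mean functions. Assume that for large $j$ they satisfy \eqref{asym} and $e_{-j}=\bar e_j$. Then $\mM(\ph):(c_j)\mapsto\sum c_je_j(\ph,\cdot)$ is a bounded Fredholm operator of index zero from $\ell^2$ to $L^2_0$. If it is injective for every $\ph$, then $\mM(\ph)$ and $\mM(\ph)^{-1}$ are bounded uniformly in $\ph$.
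\end{lemma}

\begin{proof} See Appendix B. \end{proof}

\section{\large Approximate inversion of the linearized operator}\label{sec:inv}

Finitely many exponents $c$ occur in this section and in the next one. None of them depends on $N$, on $r$, or on the numbers $\ba,\bb$ introduced below. Let $c_*\ge M+2$ be an upper bound for all of them. We fix, in this order,
\begin{equation}\label{const}
\bb:=4c_*,\qquad N:=6\bb,\qquad N'\text{ and }r\ge r_0\text{ as in Proposition \ref{prop:WKB}},\qquad\ba_0:=4(c_*+2Mr+\bb).
\end{equation}

\begin{definition}\label{def:frame}
Let $\ba\ge\ba_0$. A \emph{frame of type $(K,\ba)$} on $\mO$ consists of a number $J\in[K^{1/2},K]$, real zero mean functions $u,V_s\in\mT_K$ for $s\in S$, and zero mean functions $e_j\in\mT_K$ and real functions $\lm_j(\om,z)$ for $j\in\mJ$, $|j|\le J$. We require $e_{-j}=\bar e_j$, $\lm_{-j}=-\lm_j$, and:
\begin{itemize}
\item[(F1)] $\|u-q\|_r\le\delta_0-K^{-1}$, and \eqref{dioph} holds on $\mO$;
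\item[(F2)] $\|F(u)\|\le\delta:=K^{-\ba}$, while $\|LV_s+T_s\|$ and $\|(L+i\lm_j)e_j\|$ are at most $\eta:=K^{-\bb}$;
\item[(F3)] the norms of $V_s$, $e_j$, $\lm_j$, $\la\Om(e_j,e_{-j})\ra_\ph^{-1}$ and $\mA^{-1}$ are at most $K^{M+1}$, where $\mA$ is the matrix $\mA_{ss'}:=\la\Om(V_s,T_{s'})\ra_\ph$.
\end{itemize}
\end{definition}

Fix such a frame, with $K$ large depending on $\ba$, so that multiplicative constants can be absorbed in $K^c$. Put
\[
\chi:=\Big(\frac{\ba+2}{\ba+1}\Big)^{1/3},\qquad K_1:=K^\chi,\qquad K_2:=K^{\chi^2},\qquad K_3:=K^{\chi^3}\le K^{3/2}.
\]
A term of norm at most $C_pK^{-p}$ is called \emph{negligible}; here $C_p$ may depend on $\ba$.

We complete the frame to a family indexed by $\Z\setminus\{0\}$. For $j>J$, let $e_j$ be the quasi-mode of Proposition \ref{prop:WKB}, and let $\lm_j:=\lm(j;u)$, $e_{-j}:=\bar e_j$, $\lm_{-j}:=-\lm_j$. For $s\in S$, let $e_s:=T_s$ and $e_{-s}:=V_s$. Put also $\lm_0:=0$. The residuals are
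\[
E_j:=(L+i\lm_j)e_j\quad(j\in\mJ),\qquad E_s:=LT_s,\qquad E_{-s}:=LV_s+T_s\quad(s\in S).
\]
By \eqref{exact} and \eqref{S3}, $\|E_s\|\le K^c\delta$. Together with (F2), (F3) and \eqref{WKB1}, this gives
\begin{equation}\label{allres}
\|E_j\|\le\eta\quad\forall j\neq0,\qquad\quad e_j\prec_RR^c\ \text{ and }\ \|\lm_j\|\le R^c\quad\text{if }R\ge\max(K,|j|).
\end{equation}

Let $\mO_+$ be the compact set of the points of $\mO$ where
\begin{equation}\label{Mel}
|\om\cdot\ell+\lm_j-\lm_{j'}|\ge(K+|\ell|+|j|+|j'|)^{-n-3}
\end{equation}
for all $\ell\in\Z^n$ and $j,j'\in\mJ\cup\{0\}$ with $(\ell,j-j')\ne(0,0)$. In the rest of this section all norms are taken on $\mO_+$.

The operator $\mD_{jj'}:=\Dom+i(\lm_j-\lm_{j'})$ is invertible on smooth functions of $\ph$, which must have zero average if $j=j'$. For $R\ge\max(K,|j|,|j'|)$, the inverse of the divisor in \eqref{Mel} has norm at most $(R+|\ell|)^c$. So $\|\mD_{jj'}^{-1}g\|\le R^c\|g\|_c$. Using \eqref{S3} we obtain
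\begin{equation}\label{Dinv}
g\prec_RA\ \Rightarrow\ \mD_{jj'}^{-1}g\prec_RR^cA,\qquad\quad
g\prec_RR^c\ \Rightarrow\ \|\mD_{jj'}^{-1}g\|\le R^c\|g\|+C_pR^{-p}.
\end{equation}

Let $\Gamma_{jj'}(\ph):=\Om(e_j,e_{j'})$. Define $\Gamma^0_{jj'}:=\la\Gamma_{jj'}\ra_\ph$ if $j'=-j$ or if $j,j'\in S\cup-S$, and $\Gamma^0_{jj'}:=0$ otherwise. The matrix $\Gamma^0$ is block diagonal. By \eqref{exact}, its block on $S\cup-S$ has the form $\left(\begin{smallmatrix}0&-\mA^T\\\mA&*\end{smallmatrix}\right)$. By (F3) and \eqref{WKB1}, the block containing the index $j$ has an inverse of norm at most $\max(K,|j|)^c$.

\begin{lemma}[Almost orthogonality]\label{lem:Gram}
The matrix $W:=(\Gamma-\Gamma^0)(\Gamma^0)^{-1}$ satisfies
\[
\sum_{j,j'}\|W_{jj'}\|\,(1+\|e_{j'}\|)\le K^c\eta\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Let $R=\max(K,|j|,|j'|)$. Then $\Gamma_{jj'}\prec_RR^c$. For $j,j'\in\mJ$, \eqref{sympl} gives
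\[
\mD_{j,-j'}\Gamma_{jj'}=\Om(E_j,e_{j'})+\Om(e_j,E_{j'}).
\]
By \eqref{Dinv},
\begin{equation}\label{Gram1}
\|\Gamma_{jj'}-\Gamma^0_{jj'}\|\le R^c(\|E_j\|+\|E_{j'}\|)+C_pR^{-p}.
\end{equation}
For $s,s'\in S$ and $j\in\mJ$, the same identity gives, up to terms of norm $R^c\eta$,
\begin{gather*}
\mD_{j0}\Gamma_{s,j}=0,\qquad\mD_{j0}\Gamma_{-s,j}=-\Gamma_{s,j},\\
\mD_{00}\Gamma_{s,s'}=0,\qquad\mD_{00}\Gamma_{-s,s'}=-\Gamma_{s,s'},\qquad\mD_{00}\Gamma_{-s,-s'}=-\Gamma_{s,-s'}-\Gamma_{-s,s'} .
\end{gather*}
We apply \eqref{Dinv} to these equations in the order written, after subtracting the averages in the second line. Together with \eqref{Gram1} and \eqref{allres}, this proves $\|\Gamma_{jj'}-\Gamma^0_{jj'}\|\le K^c\eta$ for all pairs with $R\le K^4$.

Now let $R>K^4$, say $R=|j'|\ge|j|$. If $|j|\le R^{1/2}$, then $e_j\prec_{R^{1/2}}R^c$ and $\Gamma^0_{jj'}=0$, and \eqref{WKB2} gives $\|\Gamma_{jj'}\|\le C_pR^{-p}$. If $|j|>R^{1/2}$, both functions are quasi-modes, and \eqref{Gram1} is at most $R^{c-N/2}=R^{c-3\bb}$. So the sum in the statement is bounded by $K^c\eta+\sum_{R>K^4}R^{c-3\bb}\le K^c\eta$.
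\end{proof}

\begin{lemma}[Expansion]\label{lem:exp}
Let $g\in\mT_{K_1}$ have zero mean. Define the row vector $g^0:=(\Om(g,e_j))_j\,(\Gamma^0)^{-1}$. Then $g^0_j\prec_{K_2}K^c\|g\|$ for $|j|\le K_2$, and
\[
\Big\|g-\sum_{|j|\le K_2}g^0_j(\ph)\,e_j\Big\|\le K^c\eta\,\|g\| .
\]
\end{lemma}

\begin{proof}
The first statement follows from \eqref{S1} and \eqref{allres}. For $|j|>K_2$, \eqref{WKB2} gives $\|g^0_j\|\le C_p|j|^c(K_1/|j|)^p\|g\|$. Hence $\sup_j\|g^0_j\|\le K^c\|g\|$ and $\sum_{|j|>K_2}\|g^0_je_j\|\le\eta\|g\|$.

Fix $(\om,z,\ph)$. If $\sum c_je_j=0$ with $(c_j)\in\ell^2$, pairing with each $e_{j'}$ gives $(c_j)(I+W)=0$. Then $(c_j)=0$ by Lemma \ref{lem:Gram}. So $\mM(\ph)$ is injective, and by Lemma \ref{lem:Fred} it is onto.

Write $g=\sum g_je_j$ with $(g_j)\in\ell^2$. The same pairing gives $g^0=(g_j)(I+W)$, so that $(g_j)-g^0=-g^0(I+W)^{-1}W$. The Neumann series converges in the norm $\|\cdot\|$, and
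\[
\|g_{j'}-g^0_{j'}\|\le2\sup_j\|g^0_j\|\sum_j\|W_{jj'}\| .
\]
Multiply by $\|e_{j'}\|$, sum over $j'$, and use Lemma \ref{lem:Gram}.
\end{proof}

The obstructions to solving $(L+i\lm_j)v=g$ are measured by
\[
o_j(g):=\|\la\Om(g,e_{-j})\ra_\ph\|\quad(j\in\mJ),\qquad o_0(g):=\max_{s\in S}\|\la\Om(g,T_s)\ra_\ph\| .
\]

\begin{lemma}[Approximate inverse]\label{lem:inv}
Let $j\in\mJ\cup\{0\}$ with $|j|\le J$, and let $g\prec_KK^c$ have zero mean. Then there is a zero mean $v\in\mT_{K_3}$ such that
\[
\|v\|\le K^c\|g\|,\qquad\|(L+i\lm_j)v-g\|\le K^c\big(\eta\|g\|+o_j(g)\big)+C_pK^{-p}.
\]
If $j=0$ and $g$ is real, then $v$ can be taken real.
\end{lemma}

\begin{proof}
By \eqref{S2}, replacing $g$ with $\Pi_{K_1}g$ causes a negligible error. Expand the new $g$ by Lemma \ref{lem:exp}, and look for $\tilde v=\sum_{|j'|\le K_2}v_{j'}(\ph)e_{j'}$. One has
\[
(L+i\lm_j)\tilde v=\sum_{j'\in\mJ}(\mD_{jj'}v_{j'})e_{j'}+\sum_{s\in S}\big[(\mD_{j0}v_s-v_{-s})T_s+(\mD_{j0}v_{-s})V_s\big]+\sum_{j'}v_{j'}E_{j'} .
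\]
So we solve
\[
\mD_{jj'}v_{j'}=g^0_{j'}\quad(j'\in\mJ),\qquad\mD_{j0}v_{-s}=g^0_{-s},\qquad\mD_{j0}v_s=g^0_s+v_{-s}\quad(s\in S).
\]
If $j\ne0$, this is possible after discarding $\la g^0_j\ra_\ph$, whose norm is at most $K^co_j(g)$. If $j=0$, we discard $\la g^0_{-s}\ra_\ph$ and choose $\la v_{-s}\ra_\ph=-\la g^0_s\ra_\ph$. Since $\Om(g,T_{s'})=\sum_sg^0_{-s}\mA_{ss'}$, the discarded terms have norm at most $K^co_0(g)$. All other free averages are set to zero.

By \eqref{Dinv}, $v_{j'}$ and $\tilde v$ are $\prec_{K_2}K^c\|g\|$. By \eqref{allres}, $\|\sum v_{j'}E_{j'}\|\le K^c\eta\|g\|$. We take $v:=\Pi_{K_3}\tilde v$; by \eqref{S2} this adds a negligible error. For the last statement take the real part, since $L$ is real.
\end{proof}

\section{\large Nash-Moser iteration and Cantor set of parameters}\label{sec:NM}

\begin{proposition}[Inductive step]\label{prop:step}
For every $\ba\ge\ba_0$ there is $K_*(\ba)$, independent of $\e_0$ and $\mO$, with the following property. Given a frame of type $(K,\ba)$ on $\mO$ with $K\ge K_*(\ba)$, one has $K_3\ge2K$, and there is a frame of type $(K_3,\ba+1)$ on $\mO_+$, with $J_+=K_2$, such that
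\begin{equation}\label{incr}
\|u_+-u\|_r\le K^{-3\ba/4},\qquad
\|V_s^+-V_s\|_{2k+3}+\|e_j^+-e_j\|_{2k+3}+\|\lm_j^+-\lm_j\|\le K^{-3\bb/4}
\end{equation}
for all $s\in S$ and all $j\in\mJ$ with $|j|\le J_+$.
\end{proposition}

We prove the proposition and iterate it in subsection \ref{sub:it}. The measure of the parameter set is estimated in subsection \ref{sub:meas}.

\subsection{Proof of the iteration}\label{sub:it}

\begin{proof}[Proof of Proposition \ref{prop:step}]
\emph{The torus.} By \eqref{exact}, $o_0(F(u))=0$. Apply Lemma \ref{lem:inv} with $j=0$ and $g=-F(u)$, and put $u_+=u+v$. Then $\|v\|\le K^c\delta$. By \eqref{S1} and \eqref{const}, $\|v\|_r\le K^{c+2Mr}\delta\le K^{-3\ba/4}$, which also gives (F1). By \eqref{Taylor},
\[
\|F(u_+)\|\le K^c\eta\,\delta\le K^{-\ba-2}=K_3^{-\ba-1}.
\]
Replacing $u$ by $u_+$ changes each residual $E_j$, $|j|\le K_2$, by at most $K^c\delta\le K^c\eta^2$.

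\emph{The vectors $V_s$.} By \eqref{sympl} and \eqref{exact}, $\la\Om(E_{-s},T_{s'})\ra_\ph=-\la\Om(V_s,E_{s'})\ra_\ph$. Hence $o_0(E_{-s})\le K^c\delta$. Apply Lemma \ref{lem:inv} with $j=0$ and $g=-E_{-s}$, and put $V_s^+=V_s+v$. The correction has norm at most $K^c\eta$, and the new residual at most $K^c\eta^2$.

\emph{The old modes $j\in\mJ$, $0<j\le J$.} Put
\[
\hat\lm:=i\,\frac{\la\Om(E_j,e_{-j})\ra_\ph}{\la\Om(e_j,e_{-j})\ra_\ph},\qquad\|\hat\lm\|\le K^c\eta .
\]
By \eqref{sympl}, $\Dom\Om(e_j,e_{-j})=2i\,\Im\Om(E_j,e_{-j})$, so the numerator is real. The denominator is purely imaginary. Hence $\hat\lm$ is real. The function $g=-(E_j+i\hat\lm e_j)$ has $o_j(g)=0$. With $v$ given by Lemma \ref{lem:inv}, put $e_j^+=e_j+v$ and $\lm_j^+=\lm_j+\hat\lm$. Then
\[
(L+i\lm_j^+)e_j^+=(L+i\lm_j)v-g+i\hat\lm v
\]
has norm at most $K^c\eta^2$.

\emph{The new modes $J<j\le K_2$.} Put $e_j^+=\Pi_{K_3}e_j$ and $\lm_j^+=\lm_j$. By \eqref{WKB1} and \eqref{S2}, the truncation error is negligible and the residual is $O(\eta^3)$.

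Negative indices in $\mJ$ are defined by conjugation. All the new residuals are at most $K^{c_*}\eta^2=K^{-7\bb/4}\le K_3^{-\bb}$, which completes (F2). The corrections have $\|\cdot\|_{2k+3}$ norm at most $K^c\eta$, which gives \eqref{incr}. The quantities in (F3) that were already present are at most doubled. The new ones are at most $CK_2^M$. So (F3) holds with $K_3$ in place of $K$.
\end{proof}

\emph{First step.} Let $K_{(0)}:=\e_0^{-1/(\ba_0+1)}$ and $J_0:=K_{(0)}^{1/2}$. Let $\mO_0\subset\mQ\times[0,1]$ be defined by \eqref{dioph} with $K=K_{(0)}$. Denote by $L_0$ the linearized operator at $q$ for $\e=0$. Differentiating $\Dom q=\pa_x\nabla H_0(q)$ with respect to $\om_s$ gives $L_0\,\pa_{\om_s}q+\pa_{\ph_s}q=0$.

For positive $j\in\mJ$, let $e_j^0$ be the derivative $\pa\Psi/\pa\zeta_j$ along the torus, multiplied by $j^{-1/2}$. By (B1):
\begin{itemize}
\item $(L_0+i\om_j)e_j^0=0$, and $j\,\Om(e_j^0,\overline{e^0_j})$ is a fixed nonzero constant;
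\item the matrix $\Om(\pa_{\om_s}q,\pa_{\ph_{s'}}q)$ is a nonzero constant multiple of $(\pa I_{s'}/\pa\om_s)$;
\item each derivative of $e_j^0$ in $(\om,\ph)$ is $O(j^l)$ in $H^l(\T)$ for every $l$, so that $e_j^0\prec_{J_0}J_0$ for $j\le J_0$.
\end{itemize}
Apply $\Pi_{K_{(0)}}$ to $q$, $\pa_{\om_s}q$ and $e_j^0$, and take $\lm_j=\om_j$. The truncation errors are negligible. The perturbation contributes $O(\e_0)$ to $F$ and at most $\e_0K_{(0)}^c$ to the other residuals. So for small $\e_0$ we have a frame of type $(K_{(0)},\ba_0)$ on $\mO_0$, with $K_{(0)}\ge K_*(\ba_0)$.

\emph{Iteration.} Given a frame of type $(K_{(\nu)},\ba_\nu)$ on $\mO_\nu$ with $K_{(\nu)}\ge K_*(\ba_\nu)$, Proposition \ref{prop:step} gives a new frame, with a cut-off $K_{(\nu+1)}\ge2K_{(\nu)}$, on $\mO_{\nu+1}:=(\mO_\nu)_+$. We put $\ba_{\nu+1}=\ba_\nu+1$ if $K_{(\nu+1)}\ge K_*(\ba_\nu+1)$, and $\ba_{\nu+1}=\ba_\nu$ otherwise. The process continues indefinitely, and $\ba_\nu\to\infty$. By \eqref{incr},
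\begin{equation}\label{close}
\|u_\nu-q\|_r\le\e_0^{1/2}\qquad\forall\nu .
\end{equation}

\emph{Convergence.} Fix $(\om,z)\in\mO_\infty:=\bigcap\mO_\nu$. For every $s$, \eqref{S1} and \eqref{incr} give $\|u_{\nu+1}-u_\nu\|_s\le CK_{(\nu)}^{2Ms-3\ba_\nu/4}$, which is summable because $\ba_\nu\to\infty$. So $u_\nu\to u_\infty$ in $C^\infty$, and $F(u_\infty)=0$. This is statement $(i)$ of Theorem \ref{thm:main}.

By \eqref{incr}, each $e_j$ converges in $C^{2k+3}$ and each $\lm_j$ converges. In the limit all the residuals vanish. By Lemma \ref{lem:Gram} and its proof, the limit of $\Gamma$ is constant in $\ph$ and block diagonal. Each block is invertible. Indeed, once the block belongs to the frame, at step $\nu$ say, the inverse in (F3) is bounded by $K_{(\nu)}^{M+1}$, and the later changes add up to $O(K_{(\nu)}^{M+1-3\bb/4})$. So the limit family has an injective operator $\mM(\ph)$, provided this operator is bounded.

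It remains to check \eqref{asym}. Let $J_\nu<j\le J_{\nu+1}$, so that $j\le K_{(\nu)}^2$. The limit of $e_j$ differs by $O(K_{(\nu)}^{-2})$ from the function \eqref{ej} computed at $u_\nu$. Replacing $u_\nu$ by $u_\infty$ in $\varrho$, $y$ and $\s$ costs $O(jK_{(\nu)}^{-3\ba_\nu/4})=O(1/j)$, by Lemma \ref{lem:reg}. So \eqref{asym} holds with $X$ and $\beta$ computed at $u_\infty$. Lemma \ref{lem:Fred} now gives statement $(ii)$.

\subsection{Proof of the measure estimate}\label{sub:meas}

Let $\lm^0(\xi):=w(\xi)\la\Lm_0\ra_\ph$ be the principal part of \eqref{lm} at $u=q$. It is defined for all $\xi>0$ and all $(\om,z)\in\mQ\times[0,1]$. We extend it as an odd function of $\xi$.

\begin{lemma}[Group velocity]\label{lem:vel}
For all $\xi>0$,
\[
\pa_\xi\lm^0\ge C^{-1}\frac w\xi,\qquad|\pa_\om\pa_\xi\lm^0|\le C\,\theta\,\frac w\xi,\qquad\pa_z\pa_\xi\lm^0\ge C^{-1}\theta\,\frac w\xi .
\]
\end{lemma}

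\begin{proof}
The second bound holds because $\Lm_0=1$ at $\theta=0$ and $\xi\pa_\xi\theta=O(\theta)$.

For the other two, fix $\om$ and $\ph$, and put $E=w\Lm_0$ and $p=\xi y_0$. Then \eqref{eik} reads
\[
p^d+\e ap^m=E,\qquad\la p\ra_x=\xi .
\]
We regard $p$ as a function of $(E,z,x)$ through the first equation. Put $\vartheta=\e ap^m/E$ and $\mu=d+(m-d)\vartheta$. Differentiation gives $E\pa_Ep=p/\mu$ and $\pa_zp=-\vartheta p/\mu$. Let $A=\la p/\mu\ra_x$ and $A_1=\la\vartheta p/\mu\ra_x$. The second equation gives
\[
\pa_\xi E=\frac EA,\qquad\pa_zE=\frac{EA_1}A .
\]
The functions $p$, $\vartheta$, $\mu$ and $\vartheta/\mu$ are increasing in $E$. Hence $\pa_EA_1\ge0$ and $E\pa_EA\le\la p/\mu^2\ra_x\le A/d$. Therefore
\[
\pa_\xi\pa_zE=\frac EA\,\pa_E\Big(\frac{EA_1}A\Big)\ge\Big(1-\frac1d\Big)\frac{EA_1}{A^2}.
\]
The quantities $E$, $A$, $A_1$ are comparable to $w$, $\xi$, $\theta\xi$ respectively. Averaging in $\ph$ concludes the proof.
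\end{proof}

Let $\lm_j=\lm_j^{(\nu)}$ be the exponents of the completed frame at step $\nu$, with norms taken on $\mO_\nu$. We claim that
\begin{equation}\label{track}
\|\lm_j-\lm(j;u_\nu)\|\le Cj^{d-2}\qquad\forall j\in\mJ,\ j>0,
\end{equation}
uniformly in $\nu$. For $j>J_\nu$ the left-hand side vanishes. For $\nu=0$ and $j\le J_0$ the claim follows from (B2) and \eqref{lmlow}, because $\e_0J_0^m\le1$. For $j\le J_{\nu+1}$, the step from $\nu$ to $\nu+1$ changes $\lm_j$ by at most $K_{(\nu)}^{-3\bb/4}$, and $\lm(j;u)$ by at most $Cj^mK_{(\nu)}^{-3\ba_\nu/4}$. Both are at most $K_{(\nu)}^{-1}$, which is summable. This proves \eqref{track}.

Let $\rho(\xi):=\lm(\xi;u_\nu)-\lm^0(\xi)$ for $\xi\ge1$. Lemma \ref{lem:reg} and \eqref{close} give
\begin{equation}\label{rest}
\|\rho(\xi)\|+\xi\|\pa_\xi\rho(\xi)\|\le Cw(\xi)\big(\xi^{-1}+\e_0^{1/2}\big).
\end{equation}
Here and below, $w$ and $\theta$ in the bounds are evaluated at $z=0$; they vary by bounded factors for $z\in[0,1]$.

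Consider a divisor $\phi=\om\cdot\ell+\lm_j-\lm_{j'}$ with $j\ne j'$. By symmetry we may assume $j>j'\ge-j$. Put
\[
B:=(j-j')\,\frac{w(j)}j\ge j^{d-1}.
\]
We use the derivative bound in \eqref{rest} if $j'\ge1$, and the bound on $\rho$ if $j'\le0$. Together with \eqref{track} this gives
\begin{equation}\label{diff}
\lm_j-\lm_{j'}=\Delta+\Delta',\qquad\Delta:=\lm^0(j)-\lm^0(j'),\qquad\|\Delta'\|\le CB\big(j^{-1}+\e_0^{1/2}\big).
\end{equation}
Integrating Lemma \ref{lem:vel} over $[j',j]$, we get on the whole of $\mQ\times[0,1]$
\begin{equation}\label{Delta}
\Delta\ge C^{-1}B,\qquad|\pa_\om\Delta|\le C\theta(j)B,\qquad\pa_z\Delta\ge C^{-1}\theta(j)B .
\end{equation}
We choose a small $\theta_*$, then a large $j_*$, then a large $\ell_*$, and finally a small $\e_0$. We show that, except for finitely many triples $(\ell,j,j')$,
\begin{equation}\label{slab}
\big|\{(\om,z)\in\mO_\nu:|\phi|<t\}\big|\le Ct\qquad\forall t\in(0,1).
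\end{equation}
For $j=j'$ and $\ell\ne0$ this is clear. For $j\ne j'$ there are three cases.
\begin{itemize}
\item Let $j\ge j_*$ and $\theta(j)\le\theta_*$. If the set in \eqref{slab} is not empty, then $|\ell|\ge C^{-1}B$ by \eqref{diff} and \eqref{Delta}. The difference quotients of $\phi$ with respect to $\om$ in the direction of $\ell$ are then at least $|\ell|-CB(\theta_*+j_*^{-1}+\e_0^{1/2})\ge|\ell|/2$.
\item Let $j\ge j_*$ and $\theta(j)>\theta_*$. The difference quotients of $\phi$ with respect to $z$ are at least $B(C^{-1}\theta_*-Cj_*^{-1}-C\e_0^{1/2})\ge1$.
\item Let $j<j_*$ and $|\ell|\ge\ell_*$. The Lipschitz constant of $\lm_j-\lm_{j'}$ is bounded in terms of $j_*$. So the difference quotients in the direction of $\ell$ are at least $1$.
\end{itemize}
In each case \eqref{slab} follows from Fubini's theorem. These triples remove from $\mO_\nu$ a set of measure at most
\[
C\sum_{\ell,j,j'}(K_{(\nu)}+|\ell|+|j|+|j'|)^{-n-3}\le CK_{(\nu)}^{-1}.
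\]

For the remaining triples, $j<j_*$ and $|\ell|<\ell_*$. By \eqref{incr}, everything that such a triple removes at any step lies in the set $\{|\om\cdot\ell+\om_j-\om_{j'}|\le CK_{(0)}^{-1}\}$. By (B2) and (B3), this is a sublevel set of a nonzero analytic function, so its measure is bounded by a negative power of $K_{(0)}$. Finally, the complement of $\mO_0$ has measure $O(K_{(0)}^{-1/4})$. Hence there is $\alpha_0>0$ such that
\begin{equation}\label{meas}
\big|(\mQ\times[0,1])\setminus\mO_\infty\big|\le C\e_0^{2\alpha_0}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statements $(i)$ and $(ii)$ hold on $\mO_\infty$. Take $\e_0=e^{-l}$ for all large integers $l$. Let $\beta_l(\om)$ be the measure of the set of $z$ such that $(\om,z)\notin\mO_\infty$. By \eqref{meas}, $\sum_le^{\alpha_0l}\beta_l$ is integrable on $\mQ$. So $\beta_l(\om)\le C(\om)e^{-\alpha_0l}$ for almost every $\om$. Let $\mG$ be the set of the values $\e=e^{z-l}$ that are not excluded. Then
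\[
|(0,\e_*)\setminus\mG|\le C\sum_{e^{-l}<\e_*}e^{-l(1+\alpha_0)}\le C\e_*^{1+\alpha_0}.
\]

If $a$ does not depend on $u$, then $\pa_\om\Delta=0$. The argument of the first case above then applies to all $j\ge j_*$, and $z$ is never used. So the whole construction can be carried out on $\mQ\times\{0\}$, and \eqref{meas} holds for the measure in $\om$, for every small $\e=\e_0$. Finitely many cubes cover a compact set of actions up to arbitrarily small measure, and the last statement follows.
\end{proof}

\section{\large Non-existence for degenerate dispersion}\label{sec:no}

In this section $k=d-1$ and $m=2k+1$, the letter $I$ denotes a bounded open time interval, and $\|\cdot\|_{H^s}$ and $(\cdot,\cdot)$ refer to the variable $x$. The difference of two solutions satisfies a linear equation of the form
\begin{equation}\label{lin}
v_t=\pa_x(Gv+\rho),\qquad G=\e D^k\sin x\,D^k+|D|^k+b(t,x),
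\end{equation}
where $v$, $b$, $\rho$ are real and smooth, and $v$ has zero mean. We show that $v$ is determined by $\rho$ and finitely many numbers, while $\rho$ is subject to infinitely many constraints.

\begin{lemma}\label{lem:apriori}
Let $v$ be a smooth solution of \eqref{lin} on $I\times\T$. Assume that
\[
\mN:=\sup_I\|v\|_{H^{-1/2}}+\sup_I\|\rho\|_{H^1}<\infty .
\]
The following statements hold locally uniformly in $(\e,b)\in(0,\infty)\times C^\infty(\bar I\times\T)$.

$(i)$ There is a linear map $v\mapsto Zv\in\R^{n_0}$, given by finitely many Fourier coefficients at finitely many times, such that
\begin{equation}\label{det}
\sup_I\|v\|_{H^{-1/2}}\le C_1\big(|Zv|+\sup_I\|\rho\|_{H^1}\big).
\end{equation}

$(ii)$ Let $U\subset\T$ be an open arc that contains exactly one zero of $\sin x$, let $\zeta\in C_c^\infty(I\times U)$, and let $s\ge0$ be an integer. Then $\|\zeta v\|_{L^2(I;H^s)}\le C(\mN+\|\rho\|_{C^{s+1}(I\times U)})$.
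\end{lemma}

\begin{proof}
One has $\frac{d}{dt}(|D|^{-1}v,v)=([G,\mH]v,v)+2(\mH v,\rho)$, and $[G,\mH]$ is a smoothing operator. By Gronwall's inequality,
\begin{equation}\label{energy}
\sup_I\|v\|_{H^{-1/2}}\le C\big(\|v(t)\|_{H^{-1/2}}+\sup_I\|\rho\|_{H^1}\big)\qquad\forall t\in I .
\end{equation}

Let $\mu(x)$ be a smooth real weight, let $s\ge0$, and put $B=\la D\ra^s\mu\la D\ra^s$. Then
\[
\tfrac{d}{dt}(Bv,v)=((B\pa_xG-G\pa_xB)v,v)+2(B\rho_x,v).
\]
The operator $B\pa_xG-G\pa_xB$ has order $2s+2k$, it is smoothing away from $\operatorname{supp}\mu$, and its principal symbol is
\[
\e\,\tilde\mu(x)\,|\xi|^{2s+2k},\qquad\tilde\mu:=(2s+1)\,\mu\cos x-m\,\mu'\sin x .
\]
Let $\mu_1(x)$ be smooth and equal to $1$ near $\operatorname{supp}\mu$. Multiply the identity by $\zeta_0(t)^2$, where $\zeta_0\in C_c^\infty(I)$, and integrate. We obtain
\begin{equation}\label{comm}
\iint\zeta_0^2\,\tilde\mu\,|\la D\ra^{s+k}v|^2\le C\mN^2+C\int\Big(\zeta_0^2\|\mu_1v\|^2_{H^{s+k-1/2}}+|\zeta_0|\,\|\mu_1v\|^2_{H^s}+\zeta_0^2\|\mu_1\rho\|^2_{H^{s+1}}\Big)dt .
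\end{equation}

First take $s=0$, $\mu=\cos x$ and $\mu_1=1$, so that $\tilde\mu\ge1$. The terms in $v$ on the right are absorbed by interpolation and by $\|v\|_{L^2}^2\le\|v\|_{H^k}\|v\|_{H^{-1/2}}$. Hence
\begin{equation}\label{glob}
\|v\|_{L^2(I';H^k)}\le C\mN\qquad\text{for every compact interval }I'\subset I .
\end{equation}
So the frequencies $|j|>j_0$ contribute at most $C\mN/j_0$ to $\|v\|_{L^2(I';H^{-1/2})}$. By \eqref{lin}, the coefficients with $|j|\le j_0$ are Lipschitz in time with constant $C(j_0)\mN$. Sampling them on a fine grid, we get $\|v\|_{L^2(I';H^{-1/2})}\le C|Zv|+\delta'\mN$ with $\delta'$ as small as we wish. Together with \eqref{energy}, this proves $(i)$.

For $(ii)$, let $0\in(x_1,x_2)$ with $[x_1,x_2]\subset U$. Take
\[
\mu(x)=\exp\Big(-\frac{Ax^2}{(x-x_1)(x_2-x)}\Big)\quad\text{on }(x_1,x_2),\qquad\mu=0\quad\text{elsewhere}.
\]
On $(x_1,x_2)$ the function $-\mu'\sin x/(A\mu)$ is nonnegative, and it has a positive lower bound outside any neighbourhood of $0$. Hence $\tilde\mu\ge\mu/2$ for $A$ large. If the zero in $U$ is $\pi$, we use $-\mu(x-\pi)$. Starting from \eqref{glob}, apply \eqref{comm} with $s=\frac12,1,\frac32,\ldots$ on shrinking arcs and time intervals. Each application gains half a derivative, and $(ii)$ follows.
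\end{proof}

\begin{lemma}\label{lem:coker}
Fix $\e$ and $b$, and let $U_0$ be a closed arc with nonempty interior that contains no zero of $\sin x$. There is a space of dimension $n_0+2$ of real functions $\rho\in C_c^\infty(I\times\operatorname{int}U_0)$ such that, for $\rho\ne0$, equation \eqref{lin} has no smooth solution on $I\times\T$ with $\sup_I\|v\|_{H^{-1/2}}\le C_1\sup_I\|\rho\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $U_1\supset U_0$ be an open arc whose closure contains no zero of $\sin x$. Let $\chi_1\in C_c^\infty(U_1)$ be equal to $1$ near $U_0$. On $U_1$ choose $\phi(x)$ with $\phi'=|\e\sin x|^{-1/m}$, and consider
\[
\psi=\sum_{p=0}^{m+2}\xi^{-p}A_p(t,x)\,e^{i(\pm\xi^mt+\xi\phi(x))},
\]
where $\pm$ is the sign of $\sin x$ on $U_1$. Since $\phi'>0$, the operator $|D|$ acts on $\chi_1\psi$ as $D$, up to $O(\xi^{-\infty})$. With this replacement the term of order $\xi^m$ in $(\pa_t-G\pa_x)\psi$ vanishes. The following orders give linear first order differential equations in $x$ for $A_0,A_1,\ldots$, in which $t$ is a parameter and the coefficient of $\pa_xA_p$ does not vanish. The equation for $A_0$ is homogeneous.

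Solving them, we obtain functions $\psi_l$, $l=1,\ldots,n_0+2$, with disjoint compact supports in time and with leading amplitudes $A_{0,l}$ that for some $t$ vanish nowhere. The function $(\pa_t-G\pa_x)(\chi_1\psi_l)$ is the sum of a term that is $O(\xi^{-1})$ in $H^{1/2}$, and of a term supported in $\operatorname{supp}\chi_1'$ that is $O(\xi^{-1})$ in $H^{-m-1}$.

Let $0\le\zeta_1\in C_c^\infty(\operatorname{int}U_0)$ be nonzero, and let $\rho=\zeta_1\sum y_l\,\Re\psi_l$ with $y_l\in\R$ and $\max|y_l|=1$. Suppose that $v$ is a solution as in the statement. Then $\mN\le C\xi$. Every point of $\operatorname{supp}\chi_1'$ lies in an open arc that is disjoint from $U_0$ and contains exactly one zero of $\sin x$. By Lemma \ref{lem:apriori}$(ii)$, $v$ is $O(\xi)$ in $L^2_{\rm loc}(I;H^{m+1})$ near $\operatorname{supp}\chi_1'$. Testing \eqref{lin} against $\chi_1\psi_l$ gives
\[
\iint\rho\,\pa_x\psi_l=\iint v\,(\pa_t-G\pa_x)(\chi_1\psi_l)=O(1).
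\]
The left-hand side equals $\frac i2\,\xi\,y_l\iint\zeta_1\phi'|A_{0,l}|^2+O(1)$. If $|y_l|=1$ and $\xi$ is large, independently of $(y_l)$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:no}]
Let $\mX$ be the Fr\'echet space $C^\infty(\T\times\R)$. For $T>0$, let $\mZ_T$ be the set of the triples $(g,\e,u)$ in $\mX\times(0,\infty)\times C^\infty([-T,T]\times\T)$ such that $u$ is a zero mean solution and $u_t(0,\cdot)\not\equiv0$. It is a Polish space. We claim that every point $(g_0,\e_0,u_0)$ has an open neighbourhood $\mU$ in $\mZ_T$ whose projection to $\mX$ meets every translate of some finite-dimensional subspace $Y\subset\mX$ in a Lebesgue null set.

Choose $I\ni0$ and an arc $U_0$ as in Lemma \ref{lem:coker}, with $\pa_tu_0\ne0$ on $I\times U_0$. Apply the two lemmata with $\e=\e_0$ and $b=b_0:=\kappa u_0+\e_0\pa_u^2g_0(x,u_0)$. The map $(t,x)\mapsto(x,u_0(t,x))$ is a diffeomorphism of $I\times\operatorname{int}U_0$ onto its image. So there is a subspace $Y\subset\mX$ of dimension $n_0+2$ that $g\mapsto\e_0\pa_ug(x,u_0)$ maps bijectively onto the space of Lemma \ref{lem:coker}. Fix a norm on $Y$. We show that, if $\mU$ is small, any two points of $\mU$ with $g_1-g_2\in Y$ satisfy
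\begin{equation}\label{Lip}
|g_1-g_2|_Y\le C\big(|Z(u_1-u_2)|+|\e_1-\e_2|\big).
\end{equation}

Otherwise there is a sequence of such pairs, converging to $(g_0,\e_0,u_0)$, along which the bracket in \eqref{Lip} is $o(|g_1-g_2|_Y)$. We may assume that $(g_1-g_2)/|g_1-g_2|_Y\to\hat g\ne0$. The functions $v=(u_1-u_2)/|g_1-g_2|_Y$ solve \eqref{lin} with $\e=\e_1\to\e_0$, with $b\to b_0$ and $\rho\to\e_0\pa_u\hat g(x,u_0)$ in $C^\infty$, and with $Zv\to0$. By Lemma \ref{lem:apriori}, applied on two arcs that cover $\T$, they are bounded in $L^2_{\rm loc}(I;H^s)$ for every $s$. A weak limit solves the limit equation, so it is smooth. By \eqref{det} it satisfies the bound that Lemma \ref{lem:coker} excludes. This proves \eqref{Lip}.

By \eqref{Lip}, on each translate of $Y$ the projection of $\mU$ is a Lipschitz image of a subset of $\R^{n_0+1}$. Since $\dim Y=n_0+2$, the claim follows.

Cover all the spaces $\mZ_T$, $T=1,\frac12,\frac13,\ldots$, by countably many such sets $\mU_l$, with subspaces $Y_l$. Their projections are analytic sets, hence universally measurable. Given $g_*\in\mX$, let $g=g_*+\sum_lg_l$, where the $g_l$ are independent and uniformly distributed in balls of $Y_l$. Choose the radii so small that the series always converges to a point of a prescribed neighbourhood of $g_*$. By Fubini's theorem, almost surely $g$ belongs to none of the projections. Since the equation is autonomous, for such $g$ there is no non-stationary smooth solution.
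\end{proof}

\section{\large Appendix A. The Benjamin-Ono frequencies}

\begin{proof}[Proof of \textup{(B3)} for \eqref{BOfreq}]
The matrix $(\min(s,s'))_{s,s'\in S}$ is positive definite. So $I\mapsto\om$ is an invertible affine map. Let $j\ge1$ with $j\notin S$. Then
\[
\om_j=\sum_{s\in S}t_{js}\,\om_s+\rho_j,
\]
with the following constants. If $j>\max S$, we call $j$ \emph{exterior}. In this case $t_j$ is the unit vector at $\max S$, and $\rho_j=j^2-(\max S)^2>0$. Otherwise $j$ is \emph{interior}: it lies between two consecutive elements $s_-<s_+$ of $S\cup\{0\}$. Each function $\min(\cdot,s)$ is affine on $[s_-,s_+]$. So the nonzero $t_{js}$ are the barycentric weights of $j$ at $s_\pm$, where the weight at $0$ is omitted. They belong to $(0,1)$, and
\[
j=\sum_st_{js}\,s,\qquad\rho_j=-(j-s_-)(s_+-j)<0 .
\]

The relation $\om\cdot\ell+\om_j\equiv0$ is impossible because $\rho_j\ne0$. Let $j,j'\ge1$ be outside $S$. The relation $\om\cdot\ell+\om_j\pm\om_{j'}\equiv0$ means that $\rho_j\pm\rho_{j'}=0$ and $t_j\pm t_{j'}=-\ell\in\Z^n$.

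With the plus sign, one index is interior and the other is exterior, so $t_j+t_{j'}\notin\Z^n$. With the minus sign, the two indices are of the same kind. If they are exterior, $\rho_j=\rho_{j'}$ gives $j=j'$. If they are interior, the entries of $t_j-t_{j'}$ lie in $(-1,1)$, so $t_j=t_{j'}$ and again $j=j'$.
\end{proof}

\section{\large Appendix B. Proofs}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
At each $\ph$, the number $\Lm_0$ is a function of $\theta$ and of $a\in C^0(\T)$, where $a$ ranges in a convex set $\{C^{-1}\le a\le C\}$. By the implicit function theorem this function is smooth, with
\[
d\Lm_0=-\frac{\la\pa_\theta Y\,d\theta+\pa_aY\,da\ra_x}{\la\pa_\Lm Y\ra_x}.
\]
The denominator is bounded below, so by induction all the derivatives of $\Lm_0$ are bounded. The operators $\la\cdot\ra_x$ and $\pa_x^{-1}$ are bounded on $C^0(\T)$. The smooth functions in the definition of $Z$ may be modified outside the compact sets where they are used, so we may take them globally defined with bounded derivatives.

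By the chain rule we can move all the derivatives in $(\ph,x)$ onto $u$ and $\mH u$. Let $U$ be the list of the derivatives of $u$ and $\mH u$ that appear. If $r$ is large, then $\|U\|\le C$ and $\|U-U'\|\le C\|u-u'\|_r$. At each $\ph$, the function $Z[u]\in C^0(\T)$ is obtained from $(\theta,h,\om,U(\ph,\cdot))$ by composing finitely many maps whose derivatives of every order are bounded on convex sets. The bounds on their first two derivatives give the first two estimates. The dependence on $z$ through $\theta$ is harmless, because $|\pa_z\theta|\le1$.

Again by the chain rule, $\pa_\ph^\alpha\pa_x^\beta Z[u]$ is a finite sum of bounded multilinear expressions in functions $\pa_\ph^{\alpha_l}\pa_x^{\beta_l}U$, with $\sum\alpha_l=\alpha$ and $\sum\beta_l\le\beta$. If $u\in\mT_K$, then $U\prec_K1$ by \eqref{S1}, and the third estimate follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Fred}]
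Adding $e_0=1$, we may regard $\mM(\ph)$ as an operator from $\ell^2(\Z)$ to $L^2(\T)$. This changes neither the kernel nor the cokernel. Divide $e_j$ by $c_j$ and $e_{-j}$ by $\bar c_j$ for large $j$, and compose all the functions with the inverse of $X(\ph,\cdot)$. These operations and their inverses are bounded uniformly in $\ph$.

Identify $\ell^2(\Z)$ with $L^2(\T)$ by Fourier series. By \eqref{asym}, the operator becomes
\[
\widetilde\mM(\ph)=e^{i\tilde\beta}\,\Pi_++e^{-i\overline{\tilde\beta}}\,\Pi_-+\mathcal C(\ph),\qquad\tilde\beta=\beta\circ X^{-1}.
\]
Here $\Pi_\pm$ are the projections on the nonnegative and the negative frequencies. The $j$-th column of $\mathcal C(\ph)$ is $O(1/|j|)$ in $L^2$. So $\mathcal C(\ph)$ is a Hilbert-Schmidt operator, and it depends continuously on $\ph$ by dominated convergence.

Commutators of $\Pi_\pm$ with smooth functions are compact. Hence, for every $t\in[0,1]$, the operator $e^{it\tilde\beta}\Pi_++e^{-it\overline{\tilde\beta}}\Pi_-$ is Fredholm, with a parametrix obtained by changing $t$ into $-t$. At $t=0$ it is the identity, so its index is zero. The same is then true of $\widetilde\mM(\ph)$. Finally, $\widetilde\mM(\ph)$ is norm continuous on the compact set $\T^n$, and this gives the uniform bounds.
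\end{proof}

\end{document}
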